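\documentclass{article}
\usepackage[height=9in, width=6.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}

\title{A Maximum Principle for the Small-Dispersion\\ Korteweg--de Vries Equation via the Trace Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the Korteweg--de Vries (KdV) equation are bounded uniformly in space, time and the dispersion parameter $\epsilon$.
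For every initial condition $u_0\in H^s$ with $s>1/2$, on the line or the circle, the solution stays between $\inf u_0$ and $2\sup u_0-\inf u_0$, up to an error which vanishes like a power of $\epsilon$.
On the line the factor $2$ is optimal, and so is the power when $s\le1$.
We then treat initial conditions on the line with finite $p$-variation, $p<2$, assuming neither continuity nor decay, and bound the oscillation of the solution by a constant multiple of that variation.
This bound fails for $p=2$, and on the circle it fails even for $p=1$.
\end{abstract}

\section{Introduction}

The Korteweg--de Vries (KdV) equation
\begin{equation}\label{eq:KdV}
u_t+6uu_x+\epsilon^2u_{xxx}=0,\qquad u(x,0)=u_0(x),
\end{equation}
models weakly nonlinear long waves. Here $u$ is real and $\epsilon>0$ measures the dispersion.
For $\epsilon=0$ it is the inviscid Burgers equation, whose solutions remain between
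\[
u_{\min}:=\inf u_0\quad\text{and}\quad u_{\max}:=\sup u_0 .
\]
A viscous regularization preserves these bounds, but a dispersive one does not.
After the gradient catastrophe the solution of \eqref{eq:KdV} develops oscillations of wavelength $O(\epsilon)$ which overshoot $u_{\max}$.
Their height appears to be of order one in the computations of N.~J.~Zabusky and M.~D.~Kruskal \cite{ZK}.
In the modulation theory of A.~V.~Gurevich and L.~P.~Pitaevskii \cite{GP}, the leading wave produced by a step reaches $2u_{\max}-u_{\min}$.
This raises the question of whether the solution of \eqref{eq:KdV} with a general initial condition is bounded independently of $\epsilon$ and $t$, and by what constant.
Conservation of momentum and energy gives only $\|u(t)\|_{L^\infty}=O(\epsilon^{-2/3})$.

The rigorous theory of the limit $\epsilon\to0^+$ began with P.~D.~Lax and C.~D.~Levermore \cite{LL}, who found the weak limit for multi-soliton approximations of a single hump. S.~Venakides \cite{Ve} studied the periodic problem.
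Pointwise asymptotics are available for special analytic profiles in particular regions of spacetime \cite{DVZ,CG}.
The strongest result we know for general data is that of J.~Quastel and C.~A.~Rodriguez \cite[Theorem 1.6]{QR}.
For $u_0\in L^2\cap L^\infty(\R)$ they show that the weak limit of $u$ exists and lies in $[u_{\min},u_{\max}]$, and that the weak limit of $u^2$ is bounded.
These statements concern averages and do not control the height of the oscillations.

At fixed $\epsilon$, Sobolev norms are bounded uniformly in time (see \cite{KST} for the circle), with constants that depend on $\epsilon$.
Step-like data give global solutions \cite{La}. So do smooth bounded data, for which Y.~Wang \cite{Wa} bounds the amplitude by any power of $t$ greater than $2$.
Sharp amplitude bounds are classical for finite-gap and other reflectionless potentials; see \cite{Cr} and \cite[Section 6]{BT}.
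For the linear equation on the circle, K.~I.~Oskolkov \cite{Os} proved that data of bounded variation give bounded solutions.
We know of no earlier bound for \eqref{eq:KdV} that is uniform in $\epsilon$ and $t$ for a general class of initial conditions, even smooth ones.

\subsection{Direct Scattering for the KdV Equation}

The function $q(x,t):=-u(\epsilon x,\epsilon t)$ solves
\begin{equation}\label{eq:q}
q_t=6qq_x-q_{xxx},\qquad q(x,0)=q_0(x):=-u_0(\epsilon x).
\end{equation}
This equation is invariant under the scaling $q\mapsto c^2q(cx,c^3t)$ and the Galilean map $q\mapsto q(x+6ct,t)+c$. Throughout,
\[
a:=\inf q_0=-u_{\max},\qquad b:=\sup q_0=-u_{\min}.
\]
We call $q_0$ \emph{regular} if it belongs to $C_c^\infty(\R)$ (the line) or is smooth with some period $P>0$ (the circle). On the circle, spatial integrals and norms are taken over one period.

The following facts about regular data are standard \cite{DT,GT,JM,KP}.
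The spectrum of $L(t):=-\partial_x^2+q(\cdot,t)$ does not depend on $t$, so it lies in $[a,\infty)$.
For $\im z>0$, let $m(x;z)$ be the logarithmic derivative of the solution of $L(0)\psi=z\psi$ which decays at $+\infty$. Then
\begin{equation}\label{eq:Riccati}
m'=q_0-z-m^2,\qquad \im m>0 .
\end{equation}

On the line, $q(\cdot,t)$ is a Schwartz function and is bounded in $H^1$ uniformly in $t$.
The Jost solutions $f_\pm(x,t;k)$ of $L(t)f=k^2f$ are normalized by $f_\pm\sim\ee^{\pm\ii kx}$ as $x\to\pm\infty$.
They are analytic for $\im k>0$ and continuous for $\im k\ge0$, and $\ee^{\mp\ii kx}f_\pm\to1$ as $k\to\infty$, locally uniformly in $t$.
The functions $\ee^{\pm4\ii k^3t}f_\pm$ solve
\begin{equation}\label{eq:Lax}
\psi_t=(2q+4k^2)\psi_x-q_x\psi .
\end{equation}
The transmission and reflection coefficients $T$, $R$ of $q_0$ satisfy
\begin{equation}\label{eq:scat}
f_+f_-'-f_+'f_-=-\frac{2\ii k}{T(k)},\qquad
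Tf_-=\overline{f_+}\,(1+\rho),\qquad \rho(x,t;k):=R(k)\ee^{8\ii k^3t}\frac{f_+}{\overline{f_+}},
\end{equation}
the last two for real $k\neq0$. For such $k$ we have $T\ne0$, $|R|^2+|T|^2=1$ and $|R(-k)|=|R(k)|$. We put
\begin{equation}\label{eq:gamma}
\gamma(k^2):=-\log|T(k)|=-\tfrac12\log(1-|R(k)|^2)\ge\tfrac12|R(k)|^2 .
\end{equation}

On the circle, $m$ is periodic. The Floquet exponent $\Theta(z):=\int_0^Pm\dd x$ extends continuously to the real axis. It satisfies $\re\Theta\le0$ everywhere, and $\im\Theta\in\pi\Z$ on the spectral gaps.

\subsection{The Trace Formula}

Let $g(x,t;z)$ be the diagonal of the kernel of $(L(t)-z)^{-1}$, and define
\[
\sigma(x,t;\lambda):=1-\frac2\pi\arg g(x,t;\lambda+\ii0)\in[-1,1].
\]
For regular data $\sigma$ is integrable on $[a,\infty)$. The trace formula of F.~Gesztesy, H.~Holden, B.~Simon and Z.~Zhao (\cite[Theorems 1S and 2, Examples 2 and 4]{GHSZ}; see also \cite{GS}) then reads
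\begin{equation}\label{eq:trace}
q(x,t)=a+\int_a^\infty\sigma(x,t;\lambda)\dd\lambda .
\end{equation}
Since $g$ is a Herglotz function with $g\sim\frac12(-z)^{-1/2}$ as $z\to-\infty$, its exponential representation is
\begin{equation}\label{eq:exp}
\frac1{g(x,t;z)}=2\sqrt{a-z}\,\exp\left(\frac12\int_a^\infty\frac{\sigma(x,t;\lambda)}{\lambda-z}\dd\lambda\right).
\end{equation}
On the circle, $\sigma=0$ almost everywhere on the spectrum. On the line, $g=\ii Tf_+f_-/2k$, so \eqref{eq:scat} gives
\begin{equation}\label{eq:sigmaR}
\sigma(x,t;k^2)=-\frac2\pi\arg(1+\rho),\qquad|\sigma(x,t;k^2)|\le|R(k)|\qquad(k>0).
\end{equation}

The interval $[a,b]$ contributes at most $b-a$ to \eqref{eq:trace}.
If $\sigma$ vanished above $b$, we would get $2a-b\le q\le b$, which is the classical bound for reflectionless potentials. In terms of $u$ it says $u_{\min}\le u\le2u_{\max}-u_{\min}$.
Our task is to estimate the contribution of the energies above $b$.

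\subsection{Results and Outline}

\begin{definition}
A solution of \eqref{eq:KdV} obeys the maximum principle with error $\Delta$ if, for every $t\in\R$ and almost every $x$,
\begin{equation}\label{eq:MP}
u_{\min}-\Delta\le u(x,t)\le2u_{\max}-u_{\min}+\Delta .
\end{equation}
Equivalently, $|q-a|\le b-a+\Delta$.
\end{definition}

Section \ref{sec:barrier} bounds the reflection coefficient and the spectral gaps above $b$, with constants that do not depend on the size of the potential. This gives the following theorem for the global $H^s$ solution of \cite{Bo}. We write $\|f\|_{\dot H^s}:=\||\partial_x|^sf\|_{L^2}$.

\begin{theorem}\label{thm:Sob}
Let $1/2<s\le1$ and let $u_0\in H^s$, on the line or on a circle of any length. For every $\epsilon>0$, the solution of \eqref{eq:KdV} obeys the maximum principle with error
\[
\Delta=C_s\left(\epsilon^{s-1/2}\|u_0\|_{\dot H^s}\right)^{4/(2s+3)},
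\]
where $C_s$ depends only on $s$.
\end{theorem}

For example, the Zabusky--Kruskal initial condition $\cos\pi x$ gives $-1-C\epsilon^{2/5}\le u\le3+C\epsilon^{2/5}$ for all time.

Section \ref{sec:var} treats rougher data, for which we need cancellation in \eqref{eq:trace}. For a function $f$ and an interval $J$ let
\[
\Var_p(f;J):=\sup_{y_0<\dots<y_n\text{ in }J}\Big(\sum_j|f(y_j)-f(y_{j-1})|^p\Big)^{1/p},\qquad
\omega_f(h):=\sup_{|x-y|\le h}|f(x)-f(y)| .
\]
We omit $J$ when $J=\R$. A \emph{bounded solution} is a distributional solution in $L^\infty(\R^2)$ which is weak-$*$ continuous in $t$.
A.~Chapouto, R.~Killip and M.~Vi\c{s}an \cite[Theorem 1.2]{CKV} proved that such a solution is determined by its initial condition.

\begin{theorem}\label{thm:Var}
Let $1\le p<2$ and $\theta:=(2-p)/4$, and let $u_0:\R\to\R$ satisfy $0<V:=\Var_p(u_0)<\infty$. For every $\epsilon>0$, \eqref{eq:KdV} has a unique bounded solution. It obeys the maximum principle with error
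\[
\Delta=C_p\,V^{1-\theta}\,\omega_{u_0}\big(\epsilon V^{-1/2}\big)^\theta\le C_pV,
\]
where $C_p$ depends only on $p$.
\end{theorem}

The theorem covers all bounded monotone data, with or without jumps. If $u_0$ is continuous, then it is uniformly continuous because it has limits at $\pm\infty$, and so $\Delta\to0$ with $\epsilon$.
Section \ref{sec:sharp} shows that the two theorems are sharp in the following senses.

\begin{theorem}\label{thm:Sharp}\leavevmode
\begin{enumerate}
\item If $u_0\ge0$ is a Schwartz function, then $\sup_{x,t}u\to2u_{\max}$ and $\inf_{x,t}u\to0$ as $\epsilon\to0^+$.
\item Let $1/2<s\le1$. There is $c_s>0$ such that, for any prescribed positive values of $\epsilon$ and $\|u_0\|_{\dot H^s}$, Theorem \ref{thm:Sob} with $c_s$ in place of $C_s$ fails for some $u_0\in C_c^\infty(\R)$.
\item There is a continuous, compactly supported $u_0$ with $\Var_2(u_0)<\infty$ whose $L^2$ solution satisfies $\limsup_{t\to0^+}\|u(t)\|_{L^\infty}=\infty$ for every $\epsilon>0$.
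\item For $\epsilon=1$, there is no constant $C$ such that $\sup_{x,t}|u|\le C\Var_1(u_0;[0,1])$ for all smooth $u_0$ with period one and mean zero.
\end{enumerate}
\end{theorem}

Section \ref{sec:concl} lists some remaining questions.
We write $X\lesssim Y$ when $X\le CY$ with $C$ depending at most on $s$ or $p$, and $X\asymp Y$ when $X\lesssim Y\lesssim X$.
We fix a smooth $\zeta\ge0$ supported in $[-1,1]$ with integral one, and set $\zeta_h:=h^{-1}\zeta(\cdot/h)$.

\section{Reflection Above the Barrier}\label{sec:barrier}

In this section $q_0$ is regular, on the line or the circle. For $h,\eta>0$ define
\[
D(h):=\sup_{|y|\le h}\|q_0(\cdot+y)-q_0\|_{L^2},\qquad I_\eta:=[b+\eta,b+2\eta],\qquad B_\eta:=\eta^{-3/2}D(\eta^{-1/2})^2 .
\]
We compare $m$ with its WKB approximation at complex energies, and then use the sign of $\log|T|$ or $\re\Theta$ to reach the real axis.
This use of the sign goes back to P.~Deift and R.~Killip \cite{DK}. S.~Denisov \cite{De} used it locally in the energy for discrete potentials of square-summable variation.

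\subsection{The Error in the WKB Phase}

Fix $\eta>0$, and let $h:=\eta^{-1/2}$, $\tilde q:=q_0*\zeta_h$ and $v:=q_0-\tilde q$. Then
\begin{equation}\label{eq:moll}
\tilde q\le b,\qquad\|v\|_{L^2}+h\|\tilde q'\|_{L^2}\lesssim D(h).
\end{equation}
For $\re z>b$ let $\nu(x;z):=\sqrt{z-\tilde q(x)}$ be the principal root. If also $\im z>0$, define
\[
H(z):=\int\left(\ii\nu-\frac{\ii v}{2\nu}-m\right)\dd x .
\]
On the line, $\ee^{-\ii kx}f_+\to1/T$ as $x\to-\infty$, so $\int(m-\ii k)\dd x$ is a branch of $\log T(k)$, where $k=\sqrt z$.
In both geometries $H$ is therefore analytic and extends continuously to real $\lambda>b$. There
\begin{equation}\label{eq:Hreal}
\re H=\gamma\quad\text{(line)},\qquad
H=\ii S-\Theta,\quad S(\lambda):=\int_0^P\Big(\nu-\frac v{2\nu}\Big)\dd x\in\R\quad\text{(circle)}.
\end{equation}
In particular $\re H(\lambda)\ge0$.

\begin{lemma}\label{lem:WKB}
If $\re z\ge b+\eta/2$ and $\im z>0$, then $|H(z)|\lesssim\eta B_\eta/\im z$.
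\end{lemma}

\begin{proof}
Put $n:=\ii\nu$ and $w:=m-n$. Then $\im n>0$ and $\re n<0$, and \eqref{eq:Riccati} becomes
\begin{equation}\label{eq:w}
w'+(m+n)w=v-n'.
\end{equation}
The function $m+n$ takes values in the upper half-plane, and $(m+n)'=v+n'-(m+n)w$. Hence
\[
w+\big(\log(m+n)\big)'=\frac{v+n'}{m+n}=\frac v{2n}+\frac{(\log n)'}2-\frac{v+n'}{2n}\,\frac w{m+n}.
\]
Both logarithmic derivatives integrate to zero. On the circle this follows from periodicity, and on the line from $m,n\to\ii k$ as $x\to\pm\infty$. Therefore
\begin{equation}\label{eq:Hid}
H(z)=\int\frac{v+n'}{2n}\,\frac w{m+n}\dd x .
\end{equation}

Let $\kappa:=|w|/\im m$, so that $|w/(m+n)|\le\kappa$.
By \eqref{eq:Riccati}, $(\im m)'=-\im z-2\re m\im m$. Together with \eqref{eq:w} this gives
\[
\left(\frac{|w|^2}{\im m}\right)'=-2\re n\,\frac{|w|^2}{\im m}+\kappa^2\im z+\frac{2\re\big(\overline w(v-n')\big)}{\im m}\ge\kappa^2\im z-2\kappa|v-n'| .
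\]
The left side integrates to zero, so $\|\kappa\|_{L^2}\le2\|v-n'\|_{L^2}/\im z$.
Finally, $|n|\ge\sqrt{\eta/2}$ and $|n'|=|\tilde q'|/2|n|$, so $\|v\pm n'\|_{L^2}\lesssim D(h)$ by \eqref{eq:moll}.
The Cauchy--Schwarz inequality in \eqref{eq:Hid} now yields $|H(z)|\lesssim\eta^{-1/2}D(h)^2/\im z$.
\end{proof}

\subsection{Passing to Real Energies}

\begin{lemma}\label{lem:real}
For all $\eta,\alpha>0$,
\[
\int_{I_\eta}\re H\dd\lambda\lesssim\eta B_\eta,\qquad\big|\{\lambda\in I_\eta:|H(\lambda)|>\alpha\}\big|\lesssim\frac{\eta B_\eta}\alpha .
\]
\end{lemma}

\begin{proof}
Let $U$ be the upper half-disc with center $c:=b+3\eta/2$ and radius $\eta$.
The polynomial $\pi_0(z):=1-(z-c)^2/\eta^2$ is nonnegative on the diameter and at least $3/4$ on $I_\eta$. On the arc it has modulus $2\im z/\eta$.
By Lemma \ref{lem:WKB}, there is an absolute constant $C$ such that $F:=\pi_0H+CB_\eta$ has $\re F\ge0$ on $\partial U$, and hence in $U$.
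The same lemma gives $|F(z_0)|\lesssim B_\eta$ at $z_0:=c+\ii\eta/2$.

The harmonic measure of $U$ seen from $z_0$ has density $\gtrsim1/\eta$ on $I_\eta$. Thus $\int_{I_\eta}\re F\dd\lambda\lesssim\eta\re F(z_0)$, which proves the first estimate.

For the second we use Kolmogorov's argument. The harmonic function $\re\big(F/(F+\alpha/2)\big)$ is nonnegative, is at least $1/2$ where $|F|\ge\alpha/2$, and is $O(B_\eta/\alpha)$ at $z_0$.
So $\{|F|\ge\alpha/2\}\cap I_\eta$ has measure $O(\eta B_\eta/\alpha)$.
If $\alpha\ge4CB_\eta$, this set contains $\{|H|>\alpha\}\cap I_\eta$. For smaller $\alpha$ the estimate is trivial.
\end{proof}

On the line, we combine Lemma \ref{lem:real} with \eqref{eq:Hreal}, \eqref{eq:gamma}, \eqref{eq:sigmaR} and the Cauchy--Schwarz inequality. For all $x$, $t$ and $\eta$ we get
\begin{equation}\label{eq:window}
\int_{I_\eta}\gamma\dd\lambda\lesssim\eta^{-1/2}D(\eta^{-1/2})^2,\qquad\int_{I_\eta}|\sigma(x,t;\lambda)|\dd\lambda\lesssim\eta^{1/4}D(\eta^{-1/2}).
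\end{equation}

\subsection{Initial Conditions in Sobolev Spaces}

Let $1/2<s\le1$. Plancherel's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:embed}
D(h)\lesssim h^s\|q_0\|_{\dot H^s},\qquad\omega_{q_0}(h)\lesssim h^{s-1/2}\|q_0\|_{\dot H^s}.
\end{equation}
On the circle the constants do not depend on $P$, because the zero Fourier mode does not contribute to differences.

\begin{lemma}\label{lem:Sobwindow}
There is $c>0$, depending only on $s$, such that the following holds on the line and the circle. If $\delta:=\eta^{-(2s+3)/4}\|q_0\|_{\dot H^s}\le c$, then $\int_{I_\eta}|\sigma(x,t;\lambda)|\dd\lambda\lesssim\eta\delta$ for all $x$ and $t$.
\end{lemma}

\begin{proof}
On the line this follows from \eqref{eq:window} and \eqref{eq:embed}.
On the circle we rescale so that $\eta=1$, which leaves $\delta$ unchanged. We may assume $\delta>0$.
Let $G$ be the part of $I_1$ outside the spectrum. Since $|\sigma|\le1$ and $\sigma$ vanishes on the spectrum, it is enough to show that $|G|\lesssim\delta$.
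Choose $c\le1$ so that \eqref{eq:embed} gives $\omega_{q_0}(2)\le1$.

\textit{Case 1: $P<1$.} Here $a\ge b-1$. By the min-max principle, the first band begins at or below $b$ and ends at or above $a+\pi^2/P^2>b+2$. So $G$ is empty.

\textit{Case 2: $P\ge1$.} On $I_1$ we have $\nu\ge1$ and $|v|\le1$, and $\nu(x;\lambda)/\nu(x;b+1)\in[1,\sqrt2]$. Hence
\[
S'(\lambda)=\int_0^P\frac1{2\nu}\Big(1+\frac v{2\nu^2}\Big)\dd x\asymp P_*:=\int_0^P\frac{\dd x}{\nu(x;b+1)} .
\]
Within distance one of a maximum point of $q_0$ we have $\tilde q\ge b-1$, so $P_*\gtrsim1$.
The set of $\lambda\in I_1$ with $\dist(S(\lambda),\pi\Z)\le\delta$ thus consists of $O(P_*)$ intervals of length $O(\delta/P_*)$. Its measure is $O(\delta)$.

On $G$ we have $\im\Theta\in\pi\Z$, so $\dist(S,\pi\Z)\le|H|$ by \eqref{eq:Hreal}.
The rest of $G$ therefore lies in $\{|H|>\delta\}$. By Lemma \ref{lem:real} and \eqref{eq:embed}, its measure is $O(B_1/\delta)=O(\delta)$.
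\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sob}]
Let $q_0$ be regular and nonconstant, and put $\eta_0:=(\|q_0\|_{\dot H^s}/c)^{4/(2s+3)}$.
In \eqref{eq:trace} we use $|\sigma|\le1$ on $[a,b+\eta_0]$, and Lemma \ref{lem:Sobwindow} with $\eta=2^j\eta_0$ for $j\ge0$. This gives
\[
|q(x,t)-a|\le b-a+\eta_0+C\eta_0\sum_{j\ge0}2^{j(1-2s)/4}.
\]
The series converges, and $\|q_0\|_{\dot H^s}=\epsilon^{s-1/2}\|u_0\|_{\dot H^s}$. This proves the theorem for regular data.
A general $u_0$ is a limit in $H^s$, and hence a uniform limit, of regular data. The corresponding solutions converge in $L^2$ at each time \cite{Bo}, so the bound passes to the limit.
\end{proof}

\section{Initial Conditions of Finite $p$-Variation}\label{sec:var}

Theorem \ref{thm:Var} will follow from an a priori estimate.

\begin{theorem}\label{thm:apriori}
Let $1\le p<2$, and let $q_0\in C_c^\infty(\R)$ be nonzero with $\Var_p(q_0)\le1$. Put $\Omega:=\omega_{q_0}(1)$ and $\delta:=\Omega^\theta$. Then $|q(x,t)-a|\le b-a+C_p\delta$ for all $x$ and $t$.
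\end{theorem}

We keep these hypotheses and this notation until Section \ref{sec:general}. They imply $-1\le a\le0\le b\le1$ and $0<\Omega\le\delta\le1$.
By translation invariance it is enough to consider $x=0$. We fix $t$ and drop $x=0$ from the notation. The quantity
\[
Q:=1+\sup_{\R^2}|q|
\]
is finite, and no implicit constant below depends on it.

Let $p_1:=4p/(p+2)$, so that $p<p_1<2$ and $1-p/p_1=\theta$. If $J_j$ are nonoverlapping subintervals of $J$ of length at most one, then $\osc_{J_j}q_0\le\Omega$, and so
\begin{equation}\label{eq:osc}
\Big(\sum_j(\osc_{J_j}q_0)^2\Big)^{1/2}\le\Big(\sum_j(\osc_{J_j}q_0)^{p_1}\Big)^{1/p_1}\le\delta\,\Var_p(q_0;J)^{p/p_1}.
\end{equation}

\subsection{Intermediate Energies}

\begin{lemma}\label{lem:mid}
For $K,N\ge2$, at every time,
\begin{equation}\label{eq:mid}
\int_b^{4K^2}|\sigma|\dd\lambda\lesssim\delta\log K,\qquad
\int_N^{2N}|R(k)|^2\dd k\le2\int_N^{2N}\gamma(k^2)\dd k\lesssim\delta^4N^{-3}.
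\end{equation}
In particular $\int_2^\infty\big(|R(k)|+\gamma(k^2)\big)\dd k\lesssim1$.
\end{lemma}

\begin{proof}
For $0<y\le h$,
\[
\|q_0(\cdot+y)-q_0\|_{L^2}^2=\int_0^y\sum_{j\in\Z}|q_0(x+(j+1)y)-q_0(x+jy)|^2\dd x\le h\,\omega_{q_0}(h)^{2-p}.
\]
Thus
\begin{equation}\label{eq:Dh}
D(h)\le h^{1/2}\omega_{q_0}(h)^{2\theta},
\end{equation}
and \eqref{eq:window} gives $\int_{I_\eta}|\sigma|\dd\lambda\lesssim\omega_{q_0}(\eta^{-1/2})^{2\theta}$.

Take $\eta=2^j\Omega$ with $j\ge0$. If $\eta\le1$, then $\omega_{q_0}(\eta^{-1/2})\le2\eta^{-1/2}\Omega=2^{1-j/2}\Omega^{1/2}$, so these intervals contribute $O(\delta)$ in total.
Each of the $O(\log K)$ intervals with $1<\eta\le4K^2$ contributes $O(\delta^2)$, and $[b,b+\Omega]$ contributes at most $\Omega$. This proves the first estimate.
For the second, cover $[N^2,4N^2]$ by three intervals $I_\eta$ with $1\le\eta\asymp N^2$, and use \eqref{eq:window} and \eqref{eq:Dh}. The last assertion follows by summing over dyadic $N$.
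\end{proof}

The first bound in \eqref{eq:mid} diverges as $K\to\infty$. In the next three subsections we show that the signed integral of $\sigma$ over the remaining energies is $O(\delta)$ once $K$ is a large multiple of $Q$.

\subsection{The Reflection Coefficient at Time Zero}

For complex $k$ with $|k|\ge2$ let
\[
\mu(y;k):=k\sqrt{1-q_0(y)/k^2},\qquad\phi(y;k):=\int_0^y\mu(y';k)\dd y'.
\]
The function $\mu$ is analytic in $k$, and $|\mu-k|\le1/|k|$. Cauchy's estimates give
\begin{equation}\label{eq:mu}
|\partial_k^l(\mu-k)|\lesssim k^{-1-l}\qquad(k\ge4,\ 0\le l\le4).
\end{equation}
For an interval $J$, a function $v\in C^\infty_c(\R)$ and a function $F$ of $k$, we write
\[
\mathcal F_Jv(k):=\int_Jv'(y)\ee^{-2\ii\phi(y;k)}\dd y,\qquad\|F\|_N^2:=\frac1N\int_N^{2N}|F(k)|^2\dd k .
\]
The next two lemmas adapt the WKB method of M.~Christ and A.~Kiselev \cite{CK}, with variation norms used as in \cite{OSTTW}.

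\begin{lemma}\label{lem:orth}
Suppose that $\osc_Iv\le\osc_Iq_0$ for every interval $I$. Then $\|\mathcal F_Jv\|_N\lesssim\delta\Var_p(q_0;J)^{p/p_1}$ for $N\ge8$.
\end{lemma}

\begin{proof}
Let $y_j:=j/N$, $J_j:=J\cap[y_j,y_{j+1}]$ and $o_j:=\osc_{J_j}q_0$. Then
\[
\mathcal F_Jv=\sum_jc_j(k)\ee^{-2\ii\phi(y_j;k)},\qquad c_j(k):=\int_{J_j}v'(y)\ee^{-2\ii(\phi(y;k)-\phi(y_j;k))}\dd y .
\]
Subtract from $v$ one of its values on $J_j$ and integrate by parts. This gives $|c_j(k)|\lesssim o_j$ for complex $k$ with $N/4\le|k|\le8N$. Hence $|\partial_k^lc_j|\lesssim N^{-l}o_j$ on $[N/2,4N]$ for $l\le2$.

On that interval, $\phi(y_i;k)-\phi(y_j;k)$ has first $k$-derivative of size $\asymp|i-j|/N$. Its $l$-th derivative is $O(|i-j|N^{-l})$ for $l=2,3$.
Let $\chi_0\ge0$ be smooth, equal to one on $[1,2]$ and supported in $[1/2,4]$. Two integrations by parts give
\[
\frac1N\left|\int\chi_0(k/N)\,c_i\overline{c_j}\,\ee^{-2\ii(\phi(y_i;k)-\phi(y_j;k))}\dd k\right|\lesssim\frac{o_io_j}{(1+|i-j|)^2}.
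\]
Summing over $i$ and $j$ gives $\|\mathcal F_Jv\|_N^2\lesssim\sum o_j^2$, and \eqref{eq:osc} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:Born}
The function $\rho_0(k):=\rho(0,0;k)$ satisfies
\[
\int_8^\infty\Big|\rho_0(k)+\frac1{4k^2}\mathcal F_\R q_0(k)\Big|\,k\dd k\lesssim\delta .
\]
\end{lemma}

\begin{proof}
For $k\ge8$, write a solution of $L(0)\psi=k^2\psi$ as
\[
\psi=\mu^{-1/2}\big(\alpha\ee^{\ii\phi}+\beta\ee^{-\ii\phi}\big),\qquad\psi'=\ii\mu^{1/2}\big(\alpha\ee^{\ii\phi}-\beta\ee^{-\ii\phi}\big).
\]
The equation is equivalent to $\alpha'=\beta X'$, $\beta'=\alpha\overline{X}'$, where
\begin{equation}\label{eq:X}
X(y;k):=-\int_{-\infty}^y\frac{q_0'\,\ee^{-2\ii\phi}}{4\mu^2}\dd y'=-\frac14\sum_{n\ge1}k^{-2n}\mathcal F_{(-\infty,y]}\Big(\frac{q_0^n}n\Big).
\end{equation}
Since $|q_0|\le1$, Lemma \ref{lem:orth} applies to each $q_0^n/n$. Let $r:=(p_1+2)/2$ and $M(k):=\Var_r(X(\cdot;k))$.

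\textit{Step 1: $\|M\|_N\lesssim\delta N^{-2}$ for $N\ge8$.}
The function $W(y):=\Var_p(q_0;(-\infty,y])^p$ is continuous and nondecreasing, with values in $[0,1]$. It satisfies $\Var_p(q_0;[y,y'])^p\le W(y')-W(y)$.
In particular $X$ is constant wherever $W$ is, so $X$ is a continuous function of $W$.
Divide the range of $W$ into $2^n$ equal intervals, and let $X_{n,j}$ be the increment of $X$ over the $j$-th one.
By \eqref{eq:X} and Lemma \ref{lem:orth}, $\|X_{n,j}\|_N\lesssim\delta N^{-2}2^{-n/p_1}$.

Every subinterval of the range splits into maximal dyadic intervals, with at most two of each generation. Hence
$M\le2\sum_{n\ge0}\big(\sum_j|X_{n,j}|^r\big)^{1/r}$.
Since $p_1<r<2$, Minkowski's inequality gives
\[
\|M\|_N\le2\sum_{n\ge0}\Big(\sum_j\|X_{n,j}\|_N^r\Big)^{1/r}\lesssim\delta N^{-2}\sum_{n\ge0}2^{n/r-n/p_1}\lesssim\delta N^{-2}.
\]

\textit{Step 2: $|\rho_0-X(+\infty)|\lesssim M^2$.}
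We have $|\rho_0|\le1$ and $|X(+\infty)|\le M$, so we may assume that $M$ is smaller than a fixed constant.
For $r<2$, Young's inequality \cite{Yo} states that on any interval $J$ with left endpoint $y_0$,
\begin{equation}\label{eq:Young}
\Big|\int_J(f-f(y_0))\dd X\Big|\le C_r\Var_r(f;J)\Var_r(X;J).
\end{equation}
Suppose that $Z=(\alpha,\beta)$ has norm one at $+\infty$ or at $-\infty$. Its $r$-variation is finite, and \eqref{eq:Young} gives $\Var_r(Z)\lesssim(1+\Var_r(Z))M$. Thus $\Var_r(Z)\lesssim M$.

Let $\psi_1$ be the solution with $Z(+\infty)=(1,0)$. It is a multiple of $f_+$, and $\psi_1(0)=\mu(0)^{-1/2}(1+O(M))$.
Let $\psi_2$ be the solution with $(\alpha,\beta)(-\infty)=(0,1)$. It is a multiple of $f_-$, and it equals $\alpha(+\infty)\psi_1+\beta(+\infty)\overline{\psi_1}$.
Here $\beta(+\infty)=1+O(M)$, and $\alpha(+\infty)=\int\beta\dd X=X(+\infty)+O(M^2)$ by \eqref{eq:Young}. Comparing with \eqref{eq:scat}, we find
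\[
\rho_0=\frac{\alpha(+\infty)\,\psi_1(0)}{\beta(+\infty)\,\overline{\psi_1(0)}}=X(+\infty)+O(M^2).
\]

By Steps 1 and 2, $\int_N^{2N}|\rho_0-X(+\infty)|\,k\dd k\lesssim\delta^2N^{-2}$.
By Lemma \ref{lem:orth}, the terms $n\ge2$ of \eqref{eq:X} contribute $O(\delta N^{-2})$ to the corresponding integral. It remains to sum over dyadic $N\ge8$.
\end{proof}

\subsection{The Nonlinear Phase Shift}

The function $\rho_t(k):=\rho(0,t;k)$ differs from $\rho_0\ee^{8\ii k^3t}$ by a phase which depends on the solution and may grow with $t$.
We show that this phase is analytic in $k$, up to an error that is controlled uniformly in time.

\begin{lemma}\label{lem:phase}
There is a function $E$, analytic for $|k|>2$ and real for real $k$, such that
\begin{equation}\label{eq:E}
|\partial_k^lE(k)|\lesssim(1+Q|t|)\,k^{-1-l}\qquad(k\ge8,\ 0\le l\le4)
\end{equation}
and
\begin{equation}\label{eq:rhot}
\int_8^\infty\big|\rho_t(k)-\rho_0(k)\ee^{\ii(8k^3t+E(k))}\big|\,k\dd k\lesssim\delta .
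\end{equation}
\end{lemma}

\begin{proof}
Consider the region $\im k\ge0$, $|k|>1$. There $g=\ii Tf_+f_-/2k$ is finite and nonzero at all times.
For nonreal $k^2$ this is the Herglotz property, for $k^2<-1\le a$ we have $g>0$, and for real $k$ it follows from \eqref{eq:scat}.
So $f_\pm$ do not vanish, and we may use a logarithm that is continuous in time to define
\begin{equation}\label{eq:A}
A(k):=\log\frac{f_+(0,t';k)}{f_-(0,t';k)}\bigg|_{t'=0}^{t'=t}=-8\ii k^3t-\int_0^t\frac{2q(0,t')+4k^2}{g(0,t';k^2)}\dd t'.
\end{equation}
The second equality comes from \eqref{eq:Lax} and $f_-'/f_--f_+'/f_+=1/g$.
The function $A$ is continuous in the region and analytic in its interior, and it tends to zero at infinity.

\textit{Step 1: real $k$.} By \eqref{eq:scat}, $f_+/(Tf_-)=(f_+/\overline{f_+})/(1+\rho)$. Therefore
\[
\frac{\rho_t}{1+\rho_t}=\ee^{8\ii k^3t+A}\frac{\rho_0}{1+\rho_0},\qquad
|\re A|=\left|\log\Big|\frac{1+\rho_0}{1+\rho_t}\Big|\right|\le\log\frac{1+|R|}{1-|R|}\le2|R|+2\gamma .
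\]
It follows that
\begin{equation}\label{eq:rhoA}
\rho_t=\rho_0\,\ee^{\ii(8k^3t+\im A)}+O(|R|^2).
\end{equation}
This is a Taylor expansion when $|R|\le1/2$, and it is trivial otherwise.

\textit{Step 2: the semicircle $|k|=3$.} Here $\dist(k^2,[-1,\infty))\ge\im k$. Using $|\sigma|\le1$ for $\lambda\le18$, and \eqref{eq:sigmaR} with Lemma \ref{lem:mid} for $\lambda>18$, we get
\[
\frac12\int_a^\infty\frac{|\sigma|\dd\lambda}{|\lambda-k^2|}\le\frac12\int_{-1}^{18}\frac{\dd\lambda}{|\lambda-k^2|}+C\le\log\frac1{\im k}+C'.
\]
By \eqref{eq:exp}, $|1/g|\lesssim1/\im k$ at all times. Then \eqref{eq:A} gives $|A(k)|\lesssim Q|t|/\im k$.

\textit{Step 3: splitting $A$.} On the real line let $d:=\re A$ for $|k|>2$ and $d:=0$ otherwise. This function is bounded, and $\|d\|_{L^1}\lesssim1$ by Step 1 and Lemma \ref{lem:mid}. For $\im k>0$ put
\[
\mathcal C(k):=\frac1{\pi\ii}\int_\R\frac{d(k')}{k'-k}\dd k',\qquad E:=-\ii(A-\mathcal C).
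\]
Then $|\mathcal C(k)|\lesssim1/\im k$, and $\re\mathcal C$ is the Poisson integral of $d$.
So $\im E$ tends to zero at every real $k$ with $|k|>2$, and $E$ extends by Schwarz reflection to all of $|k|>2$.
Since $\im E$ is bounded near infinity, the singularity there is removable. Letting $k\to\ii\infty$ shows that $E(\infty)=0$.

On $|k|=3$, Step 2 gives $|E|\lesssim(1+Q|t|)/|\im k|$, while $|k-9/k|=2|\im k|$.
We apply the maximum modulus principle to $(k-9/k)E(k)$ in $|k|\ge3$. This gives $|E(k)|\lesssim(1+Q|t|)/|k|$ for $|k|\ge4$, and \eqref{eq:E} follows from Cauchy's estimates.

For almost every $k>2$ we have $\im A=E+\tilde d$, where $\tilde d$ is the Hilbert transform of $d$.
The weak-type $(1,1)$ inequality gives $\int\min(1,|\tilde d|)^2\dd k\lesssim\|d\|_{L^1}\lesssim1$.
By \eqref{eq:rhoA} and \eqref{eq:mid}, the part of the integral \eqref{eq:rhot} over $[N,2N]$ is at most a constant times
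\[
N\int_N^{2N}\big(|R|^2+|R|\min(1,|\tilde d|)\big)\dd k\lesssim\delta^2N^{-1/2}.
\]
Summing over dyadic $N\ge8$ proves \eqref{eq:rhot}.
\end{proof}

By \eqref{eq:sigmaR}, $\sigma(0,t;k^2)=-\frac2\pi\im\rho_t+O(|R|^2)$. Lemmas \ref{lem:mid}, \ref{lem:Born} and \ref{lem:phase} therefore combine to give
\begin{equation}\label{eq:sigmaapprox}
\int_8^\infty\left|2k\,\sigma(0,t;k^2)-\frac1{\pi k}\im\int_\R q_0'(y)\ee^{\ii\Psi(y;k)}\dd y\right|\dd k\lesssim\delta,
\qquad\Psi:=8k^3t+E(k)-2\phi(y;k).
\end{equation}

\subsection{Cancellation at High Energies}

Fix a smooth even function $\chi$ which equals one on $[-1,1]$, vanishes outside $[-2,2]$ and is nonincreasing on $[0,\infty)$.
The phase $\Psi$ is a perturbation of an odd cubic polynomial, so the next lemma is of the same type as the Stein--Wainger bound \cite{SW} for polynomial phases.

\begin{lemma}\label{lem:tail}
There is $C_0\ge8$, depending only on $p$, such that for $K=C_0Q$,
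\[
\left|\int_0^\infty\big(1-\chi(k/K)\big)\,\sigma(0,t;k^2)\,2k\dd k\right|\lesssim\delta .
\]
\end{lemma}

\begin{proof}
Let $\vartheta(k):=\chi(k)-\chi(2k)$, and let $N$ run over $2K,4K,8K,\dots$. Then $1-\chi(k/K)=\sum_N\vartheta(k/N)$.
By \eqref{eq:sigmaapprox}, it is enough to bound the partial sums of
\begin{equation}\label{eq:sumN}
\sum_N\frac1\pi\im\int_\R q_0'(y)F_N(y)\dd y,\qquad F_N(y):=\int_0^\infty\vartheta(k/N)\ee^{\ii\Psi(y;k)}\frac{\dd k}k ,
\end{equation}
by $O(\delta)$.
For a function $F$ put $[F]:=|F|+|F'|/N$. We integrate by parts on each interval $J_j=[j/N,(j+1)/N]$, as in Lemma \ref{lem:orth}, to obtain
\begin{equation}\label{eq:cells}
\Big|\int_\R q_0'F\dd y\Big|\lesssim\sum_j(\osc_{J_j}q_0)\sup_{J_j}[F].
\end{equation}

Introduce $\kappa:=k/N\in[1/2,2]$, $Y:=Ny$ and $\tau:=N^3t$. By \eqref{eq:mu}, \eqref{eq:E} and $N\ge Q$,
\begin{equation}\label{eq:Psi1}
\Psi=8\tau\kappa^3-2Y\kappa+\Psi_1,\qquad|\partial_\kappa^l\Psi_1|\lesssim\frac{1+|\tau|+|Y|}N\qquad(0\le l\le4).
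\end{equation}
In these variables
\[
F_N=\int_0^\infty\vartheta(\kappa)\ee^{\ii\Psi}\frac{\dd\kappa}\kappa,\qquad\frac{F_N'}N=-2\ii\int_0^\infty\vartheta(\kappa)\frac\mu k\ee^{\ii\Psi}\dd\kappa .
\]
The function $\mu/k-1$ and its first four $\kappa$-derivatives are $O(N^{-2})$.
We take $C_0$ so large that $\Psi_1$ can be absorbed in the lower bounds for the phase below.

\textit{Case 1: $|\tau|>1$.}
If $|Y|\le|\tau|$ or $|Y|\ge100|\tau|$, then $|\partial_\kappa\Psi|\gtrsim|\tau|+|Y|$. Three integrations by parts give $[F_N]\lesssim(|\tau|+|Y|)^{-3}$.
For the remaining $Y$ we have $|\partial_\kappa^2\Psi|\gtrsim|\tau|$, and van der Corput's lemma \cite[Chapter VIII]{St} gives $[F_N]\lesssim|\tau|^{-1/2}$.
These values of $Y$ meet $O(|\tau|)$ of the intervals $J_j$. By \eqref{eq:cells}, \eqref{eq:osc} and H\"older's inequality,
\[
\Big|\int_\R q_0'F_N\dd y\Big|\lesssim\delta\big(|\tau|^{-1/2}|\tau|^{1-1/p_1}+|\tau|^{-2}\big)\lesssim\delta|\tau|^{1/2-1/p_1}.
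\]
Since $p_1<2$, the sum over all $N$ with $|\tau|>1$ is $O(\delta)$.

\textit{Case 2: $|\tau|\le1$.}
We compare $F_N$ with $F_N^0(y):=\int_0^\infty\vartheta(\kappa)\ee^{-2\ii Y\kappa}\dd\kappa/\kappa$. Write
\[
\ee^{\ii\Psi}-\ee^{-2\ii Y\kappa}=\ii(8\tau\kappa^3+\Psi_1)\int_0^1\ee^{\ii(-2Y\kappa+c(8\tau\kappa^3+\Psi_1))}\dd c .
\]
By \eqref{eq:Psi1}, the prefactor and its derivatives are $O(|\tau|+(1+|Y|)/N)$. For $|Y|\ge100$, each phase on the right has derivative of size $\asymp|Y|$.
We integrate by parts three times for such $Y$, and estimate directly otherwise. The term containing $\mu/k-1$ is treated in the same way. The result is
\[
[F_N-F_N^0]\lesssim(|\tau|+N^{-1})(1+|Y|)^{-2}.
\]
By \eqref{eq:cells}, replacing $F_N$ with $F_N^0$ in \eqref{eq:sumN} costs $O(\Omega(|\tau|+N^{-1}))$. The sum of these costs over $|\tau|\le1$ is $O(\Omega)$.

The terms with $F_N^0$ telescope. Let $\check\chi(y):=\pi^{-1}\int_\R\chi(k)\ee^{2\ii ky}\dd k$, a Schwartz function with integral one. An integration by parts in $y$ gives
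\[
\frac1\pi\im\int_\R q_0'F_N^0\dd y=\Lambda_N-\Lambda_{N/2},\qquad\Lambda_N:=\int_\R q_0(y)\,N\check\chi(Ny)\dd y .
\]
Since $|q_0(y)-q_0(0)|\le(1+|y|)\Omega$, we have $|\Lambda_N-q_0(0)|\lesssim\Omega$ for $N\ge1$.
The values of $N$ with $|\tau|\le1$ are consecutive, so their contribution to any partial sum is $O(\Omega)$. As $\Omega\le\delta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Take $K=C_0Q$. In \eqref{eq:trace} we use $|\sigma|\le1$ on $[a,b]$, and split the integral over $\lambda>b$ with the cutoff $\chi(\sqrt\lambda/K)$. Lemmas \ref{lem:mid} and \ref{lem:tail} give
\begin{equation}\label{eq:boot}
|q(x,t)-a|\le b-a+C\delta\log(C_0Q)
\end{equation}
at $x=0$, and hence at every $(x,t)$. Taking the supremum, we get $Q\le4+C\log(C_0Q)$.
Since $Q$ is finite, it is bounded by a constant depending only on $p$. Inserting this in \eqref{eq:boot} proves the theorem.
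\end{proof}

\subsection{General Initial Conditions}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{thm:Var}]
Uniqueness is \cite[Theorem 1.2]{CKV}. For existence we pass to \eqref{eq:q}.
After a Galilean map and the scaling with $c=(3V)^{-1/2}$, we may assume that
\[
a\le0\le b,\qquad\Var_p(q_0)=\tfrac13,\qquad\omega_{q_0}(1)=(3V)^{-1}\omega_{u_0}\big(\epsilon(3V)^{-1/2}\big).
\]
It is then enough to construct a bounded solution with
\begin{equation}\label{eq:goal}
2a-b-C_p\,\omega_{q_0}(1)^\theta\le q\le b+C_p\,\omega_{q_0}(1)^\theta .
\end{equation}

Let $q_0^j:=\chi(\cdot/j)\,(q_0*\zeta_{1/j})$. These functions take values in $[a,b]$ and converge to $q_0$ almost everywhere.
Since $|q_0|\le1/3$ and $\Var_1(\chi)=2$, they satisfy $\Var_p(q_0^j)\le1$. Also $\omega_{q_0^j}(1)\le\omega_{q_0}(1)+O(1/j)$.
By Theorem \ref{thm:apriori}, the solutions $q^j$ are uniformly bounded, and they satisfy \eqref{eq:goal} up to an error that tends to zero.

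Compactness comes from T.~Kato's local smoothing argument \cite{Ka}.
Put $w:=q_0^j*\zeta$, $v:=q^j-w$ and $\varphi(x):=2+\tanh x$.
By \eqref{eq:Dh}, the functions $v(\cdot,0)$, $w'$ and $w'''$ are bounded in $L^2$ uniformly in $j$. The functions $v$, $w$ and $w'$ are uniformly bounded. From \eqref{eq:q},
\[
\frac{\mathrm d}{\mathrm dt}\int\varphi v^2\dd x+3\int\varphi'v_x^2\dd x=\int(\varphi'''-4\varphi'v+6\varphi w'-6\varphi'w)v^2\dd x+2\int\varphi v(6ww'-w''')\dd x .
\]
The right side is $O(1+\int\varphi v^2\dd x)$. By Gronwall's inequality, $q^j_x$ is bounded in $L^2$ on compact subsets of $\{t\ge0\}$. The symmetry $(x,t)\mapsto(-x,-t)$ gives the same for $t\le0$.

By the equation, $q^j_t$ is bounded in $L^\infty_tH^{-3}_{\mathrm{loc}}$.
The Aubin--Lions and Arzel\`a--Ascoli theorems give a subsequence which converges in $L^2_{\mathrm{loc}}(\R^2)$, and also weak-$*$ in $L^\infty(\R)$ locally uniformly in $t$.
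The limit is a bounded solution with initial condition $q_0$, and it satisfies \eqref{eq:goal}.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We prove the four parts of Theorem \ref{thm:Sharp} in order.

\subsection{The Factor Two}

Let $u_0\ge0$ be a nonzero Schwartz function. Theorem \ref{thm:Sob} gives $-o(1)\le u\le2u_{\max}+o(1)$, and $\inf u\le\inf u_0=0$.
By the min-max principle, the lowest eigenvalue $-\kappa^2$ of $-\epsilon^2\partial_x^2-u_0$ tends to $-u_{\max}$. This is also the lowest eigenvalue of $L(0)$.
The long-time asymptotics of KdV \cite{GT} state that, for some $x_0$,
\[
q(x+4\kappa^2t,t)\to-2\kappa^2\cosh^{-2}\big(\kappa(x-x_0)\big)\qquad\text{as }t\to+\infty .
\]
Hence $\sup u\ge2\kappa^2=2u_{\max}-o(1)$. \qed

\subsection{The Size of the Error}

Choose $U_0\in C_c^\infty(\R)$ with $U_0\ge0$ and $U_0(x)=x^2+x^3$ near $0$. Let $U$ be the solution of \eqref{eq:KdV} with $\epsilon=1$ and this initial condition.
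Then $U(0,0)=0$ and $U_t(0,0)=-6$, so $\inf U<0$.

For $A,\ell>0$, the function $u(x,t):=AU(x/\ell,At/\ell)$ solves \eqref{eq:KdV} with $\epsilon=\ell\sqrt A$. It satisfies
\[
u_{\min}-\inf u=A\,|\inf U|,\qquad\epsilon^{s-1/2}\|u_0\|_{\dot H^s}=A^{(2s+3)/4}\|U_0\|_{\dot H^s}.
\]
By choosing $A$ and $\ell$ we can prescribe $\epsilon$ and $\|u_0\|_{\dot H^s}$. Any $c_s<|\inf U|\,\|U_0\|_{\dot H^s}^{-4/(2s+3)}$ has the required property. \qed

\subsection{The Endpoint $p=2$}

Let $\mathcal B$ be the Banach space of real continuous functions supported in $[0,1]$ for which the norm $\Var_2$ is finite. For $h>0$ define a bounded linear functional on $\mathcal B$ by
\[
\Gamma_hf:=\int_\R h^{-1}(\Ai*\zeta_{\sqrt h})(-y/h)\,f(y)\dd y .
\]
We first show that $\|\Gamma_h\|\to\infty$ as $h\to0^+$.
The $n$-th interval between consecutive zeros of $\Ai(-y)$ has length $\asymp n^{-1/3}$. On it $|\Ai(-y)|$ is concave, with maximum $m_n\asymp n^{-1/6}$.
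Let $f_L(y):=n^{-1/2}\Ai(-y)/m_n$ on this interval for $n\le L$, and let $f_L:=0$ elsewhere. Since $f_L$ vanishes at the endpoints of these intervals,
\[
\Var_2(f_L)^2\lesssim\sum_{n\le L}\frac1n,\qquad\int_\R\Ai(-y)f_L(y)\dd y\asymp\sum_{n\le L}\frac1n .
\]
For small $h$ the function $f_L(\cdot/h)$ lies in $\mathcal B$, and $\Gamma_h(f_L(\cdot/h))\to\int\Ai(-y)f_L\dd y$.
Thus $\liminf_{h\to0^+}\|\Gamma_h\|\gtrsim\sqrt{\log L}$ for every $L$.
By the uniform boundedness principle there are $u_0\in\mathcal B$ and $h_j\to0$ with $|\Gamma_{h_j}u_0|\to\infty$.

Fix $\epsilon$, and let $t:=h^3/3\epsilon^2$ and $\ell:=h^{3/2}$. The kernel of $\ee^{-\epsilon^2t\partial_x^3}$ is $h^{-1}\Ai(\cdot/h)$, so $\Gamma_hu_0=(\zeta_\ell*\ee^{-\epsilon^2t\partial_x^3}u_0)(0)$.
By Duhamel's formula and conservation of the $L^2$ norm, the Fourier transform of $u(t)-\ee^{-\epsilon^2t\partial_x^3}u_0$ at frequency $\xi$ is at most $3t|\xi|\|u_0\|_{L^2}^2$ in modulus. Therefore
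\[
\|u(t)\|_{L^\infty}\ge|(\zeta_\ell*u(t))(0)|\ge|\Gamma_hu_0|-Ct\ell^{-2}\|u_0\|_{L^2}^2\ge|\Gamma_hu_0|-C\epsilon^{-2}\|u_0\|_{L^2}^2 .
\]
The right side tends to infinity along $h=h_j$. \qed

\subsection{Bounded Variation on the Circle}

We use the Birkhoff coordinates for \eqref{eq:q} on functions with period one and mean zero, restricted to the first $L$ modes. The following facts are proved in \cite{KP}.
After rescaling each coordinate, these coordinates define a real analytic map $\Phi:\C^L\to H^1$, whose values are smooth functions, with
\[
\Phi(z)=\re\sum_{n=1}^Lz_n\ee^{2\pi\ii nx}+O(|z|^2).
\]
The flow rotates each $z_n$ with a frequency that depends analytically on $(|z_1|^2,\dots,|z_L|^2)$. The Jacobian of this frequency map at the origin is diagonal and invertible.

Let $c_n:=\frac1n\big(1-\frac n{L+1}\big)$. The derivative of $\sum_{n\le L}c_n\sin2\pi nx$ is $\pi(\mathcal K_L-1)$, where $\mathcal K_L$ is the Fej\'er kernel. So this sum has variation at most $2\pi$ over a period.
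The frequency map is a local diffeomorphism. For small $h>0$ we may therefore choose $z_n=-\ii hc_n+o(h)$ so that the $L$ frequencies are rationally independent.
The initial condition $\Phi(z)$ has variation at most $2\pi h+o(h)$.
By Kronecker's theorem, its orbit comes arbitrarily close to $\Phi(|z_1|,\dots,|z_L|)$, whose value at $x=0$ is $h\sum c_n+o(h)$.
Letting $h\to0^+$, we see that any admissible constant satisfies $2\pi C\ge\sum c_n\ge\log L-1$. Since $L$ is arbitrary, there is no such constant. \qed

\section{Conclusion}\label{sec:concl}

Theorems \ref{thm:Sob} and \ref{thm:Var} show that, for the continuous data they cover, the height $2u_{\max}-u_{\min}$ of the leading wave in the Gurevich--Pitaevskii problem is an asymptotic upper bound for all time. The bound does not depend on how many dispersive shock waves form or how often they interact.

Several questions remain. For data with jumps we have not determined the best constant $C_1$, which must account for a Gibbs phenomenon.
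On the circle, Theorem \ref{thm:Sharp} excludes a bound that is linear in the total variation, in contrast with Oskolkov's theorem. It does not decide whether one periodic step function can have an unbounded solution.
We also do not know which periodic data reach the height $2u_{\max}-u_{\min}$ as $\epsilon\to0^+$.
Finally, our proofs use the conservation of the spectrum, so they do not apply when a viscous term is added to \eqref{eq:KdV}. It would be interesting to have a bound that is uniform in both viscosity and dispersion.

\begin{thebibliography}{99}
\bibitem{BT} M.~Bertola and A.~Tovbis, Maximum amplitudes of finite-gap solutions for the focusing nonlinear Schr\"odinger equation, arXiv:1601.00875.
\bibitem{Bo} J.~Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II, \emph{Geom. Funct. Anal.} 3 (1993).
\bibitem{CKV} A.~Chapouto, R.~Killip and M.~Vi\c{s}an, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, arXiv:2209.07501.
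\bibitem{CK} M.~Christ and A.~Kiselev, WKB and spectral analysis of one-dimensional Schr\"odinger operators with slowly varying potentials, \emph{Comm. Math. Phys.} 218 (2001).
\bibitem{CG} T.~Claeys and T.~Grava, Solitonic asymptotics for the Korteweg--de Vries equation in the small dispersion limit, \emph{SIAM J. Math. Anal.} 42 (2010).
\bibitem{Cr} W.~Craig, The trace formula for Schr\"odinger operators on the line, \emph{Comm. Math. Phys.} 126 (1989).
\bibitem{DK} P.~Deift and R.~Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, \emph{Comm. Math. Phys.} 203 (1999).
\bibitem{DT} P.~Deift and E.~Trubowitz, Inverse scattering on the line, \emph{Comm. Pure Appl. Math.} 32 (1979).
\bibitem{DVZ} P.~Deift, S.~Venakides and X.~Zhou, An extension of the steepest descent method for Riemann--Hilbert problems: the small dispersion limit of the Korteweg--de Vries equation, \emph{Proc. Natl. Acad. Sci. USA} 95 (1998).
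\bibitem{De} S.~A.~Denisov, On a conjecture by Y.~Last, arXiv:0908.3681.
\bibitem{GHSZ} F.~Gesztesy, H.~Holden, B.~Simon and Z.~Zhao, Trace formulae and inverse spectral theory for Schr\"odinger operators, \emph{Bull. Amer. Math. Soc.} 29 (1993).
\bibitem{GS} F.~Gesztesy and B.~Simon, The xi function, \emph{Acta Math.} 176 (1996).
\bibitem{GT} K.~Grunert and G.~Teschl, Long-time asymptotics for the Korteweg--de Vries equation via nonlinear steepest descent, \emph{Math. Phys. Anal. Geom.} 12 (2009).
\bibitem{GP} A.~V.~Gurevich and L.~P.~Pitaevskii, Nonstationary structure of a collisionless shock wave, \emph{Sov. Phys. JETP} 38 (1974).
\bibitem{JM} R.~Johnson and J.~Moser, The rotation number for almost periodic potentials, \emph{Comm. Math. Phys.} 84 (1982).
\bibitem{KP} T.~Kappeler and J.~P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem{KST} T.~Kappeler, B.~Schaad and P.~Topalov, Qualitative features of periodic solutions of KdV, arXiv:1110.0455.
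\bibitem{Ka} T.~Kato, On the Cauchy problem for the (generalized) Korteweg--de Vries equation, \emph{Adv. Math. Suppl. Stud.} 8 (1983).
\bibitem{La} T.~Laurens, KdV on an incoming tide, arXiv:2104.11748.
\bibitem{LL} P.~D.~Lax and C.~D.~Levermore, The small dispersion limit of the Korteweg--de Vries equation I--III, \emph{Comm. Pure Appl. Math.} 36 (1983).
\bibitem{OSTTW} R.~Oberlin, A.~Seeger, T.~Tao, C.~Thiele and J.~Wright, A variation norm Carleson theorem, \emph{J. Eur. Math. Soc.} 14 (2012).
\bibitem{Os} K.~I.~Oskolkov, A class of I.~M.~Vinogradov's series and its applications in harmonic analysis, in \emph{Progress in Approximation Theory}, Springer, 1992.
\bibitem{QR} J.~Quastel and C.~A.~Rodriguez, Hydrodynamic large deviations for the Airy lines and the zero dispersion limit of the Kadomtsev--Petviashvili equation, arXiv:2612.23660.
\bibitem{St} E.~M.~Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
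\bibitem{SW} E.~M.~Stein and S.~Wainger, The estimation of an integral arising in multiplier transformations, \emph{Studia Math.} 35 (1970).
\bibitem{Ve} S.~Venakides, The zero dispersion limit of the Korteweg--de Vries equation with periodic initial data, \emph{Trans. Amer. Math. Soc.} 301 (1987).
\bibitem{Wa} Y.~Wang, Global well-posedness of the Korteweg--de Vries equation with smooth non-decaying initial data, arXiv:2612.41665.
\bibitem{Yo} L.~C.~Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936).
\bibitem{ZK} N.~J.~Zabusky and M.~D.~Kruskal, Interaction of ``solitons'' in a collisionless plasma and the recurrence of initial states, \emph{Phys. Rev. Lett.} 15 (1965).
\end{thebibliography}

\end{document}
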